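\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\epsilon}
\newcommand{\UN}{\Upsilon_{\rm NS}}
\newcommand{\UR}{\Upsilon_{\rm R}}
\newcommand{\bC}{\mathbf C}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sd}{\mathsf d}
\newcommand{\sg}{\mathsf g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The super DOZZ formula for Ramond insertions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
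In $N=1$ supersymmetric Liouville theory, a Gaussian multiplicative chaos plays the role of the mass of a Majorana fermion. We prove that the regularized path integral of this theory, with two Ramond insertions and one Neveu--Schwarz insertion, converges to the exact formula predicted in 1996. The result holds for every sub-critical coupling and for all weights satisfying the Seiberg bounds. The cut-off Hamiltonian is a sum of squares, and we derive from this the uniform estimates needed to prove a hypergeometric equation. That equation gives one shift relation, which a growth bound in the imaginary direction allows us to solve. The predicted constant for three Neveu--Schwarz fields is recovered as a coefficient of a four-point function.
\end{abstract}

\section{Introduction and main result}

Gaussian multiplicative chaos (GMC) is the random measure obtained by exponentiating a log-correlated Gaussian field. Its integer moments are Coulomb gas integrals. In a few symmetric situations, physicists guessed the other moments by continuing these integrals in their dimension, and several of the guesses are now theorems. Kupiainen, Rhodes and Vargas \cite{KRV} proved the DOZZ formula for the Liouville conformal field theory built in \cite{DKRV}. Remy \cite{Remy} found the law of the total mass on the circle, and Remy and Zhu \cite{RZ} found it on the interval. In all these works the path integral is the Laplace transform of a positive random variable, and the analysis rests on that fact.

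Polyakov \cite{Pol} introduced a supersymmetric version of Liouville theory to describe fermionic strings. Its structure constants, the super DOZZ formulas, were proposed by Rashkov and Stanishkov \cite{RS} and by Poghossian \cite{Pog}; in the Ramond sector we follow \cite{Pog}. They have been rederived within the conformal bootstrap \cite{FH,BBNZ} and are a basic input in two-dimensional superstring theory, see \cite{CMRTZ}. To our knowledge none of them has been proved from the path integral. The methods above do not apply directly. The bosonic potential diverges like a power of the cut-off, and it has to be cancelled by a fermionic Pfaffian whose mass is a GMC. It is not even clear that the regularized correlation functions stay bounded.

We prove the formula for the two structure constants with Ramond insertions, in the whole sub-critical range.

Here is the framework. Fix $b\in(0,1)$ and $\mu>0$, and set $Q=b+1/b$. The parameter $\gamma\in(0,2)$ of \cite{RZ} is $2b$. We work on the cylinder of points $x=(t,\theta)$, identified with $z=e^{t+i\theta}$, and write $\oint=\frac1{2\pi}\int_0^{2\pi}d\theta$. The field is $\phi=c_t+\varphi$. Here $c_t=c+\sqrt2B_t$ for a two-sided Brownian motion $B$, and $\varphi$ is an independent centered Gaussian field with
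\[
\E[\varphi(t,\theta)\varphi(t',\theta')]=2\ln\frac1{|1-e^{-|t-t'|+i(\theta-\theta')}|}.
\]
Fix an even function $\varrho\in C_c^\infty(-1,1)$ with $0\le\varrho\le1$ and $\varrho=1$ on $[-\frac12,\frac12]$. For $r\in(0,1]$ let $S_r$ multiply the $n$-th Fourier coefficient in $\theta$ by $\varrho(rn)$. Put $\phi^r=S_r\phi$, $\varphi^r=S_r\varphi$ and
\[
V_\alpha^r=e^{\alpha\phi^r-\frac{\alpha^2}2\E[(\varphi^r)^2]},\qquad m=\mu V_b^\eps .
\]
Thus $m$ is a regularized GMC, with cut-off $\eps\le\frac14$. Note that $V^1_\alpha=e^{\alpha c_t}$.

The fermions are $\psi(\theta)=\sum_{n\in\mathbb Z}\psi_ne^{-in\theta}$ and $\bar\psi(\theta)=\sum_{n\in\mathbb Z}\bar\psi_ne^{in\theta}$. The two families anticommute with each other, and each satisfies $\{\psi_k,\psi_n\}=\delta_{k+n,0}$, $\psi_n^*=\psi_{-n}$. We set $\psi^r=S_r\psi$ and $\bar\psi^r=S_r\bar\psi$. These operators act on the Fock space $\mathcal F$ built over a ground space $\mathbb C^2$, which is killed by the positive modes. On $\mathbb C^2$ the operator $\sigma=2i\psi_0\bar\psi_0$ has eigenvalues $\pm1$, corresponding to the spin and disorder fields of the Ising model. Let $\mathcal U$ solve
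\[
\dot{\mathcal U}(t)=-\Big(\sum_{n\ge1}n(\psi_{-n}\psi_n+\bar\psi_{-n}\bar\psi_n)-2ib\oint m(t,\cdot)\,\psi^\eps\bar\psi^\eps\Big)\mathcal U(t),\qquad\mathcal U(-T)=1 .
\]
The Pfaffian ${\rm Pf}_T(m)$ is the compression of $\mathcal U(T)$ to $\mathbb C^2$. It involves finitely many modes and commutes with $\sigma$. The regularized three-point function is
\begin{equation}\label{def}
\bC_\eps(p_1,\alpha,p_3)=\lim_{T\to\infty}e^{-T(p_1^2+p_3^2)}\int_{\mathbb R}\E\Big[e^{-p_1c_{-T}-p_3c_T}\,V^\eps_\alpha(0,0)\,{\rm Pf}_T(m)\,e^{-\int_{-T}^T\oint(S_\eps m)^2dt}\Big]dc .
\end{equation}
We write $\bC_\eps=\bC_\eps^++\bC_\eps^-\sigma$. This is the path integral for the usual action \cite{BBNZ} with cosmological constant $\mu/(2\pi b)$. It has Ramond insertions of weights $\frac Q2-p_1$ and $\frac Q2-p_3$ at $z=0$ and $z=\infty$, and a Neveu--Schwarz insertion of weight $\alpha$ at $z=1$. No counterterm is added. The Seiberg bounds read
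\begin{equation}\label{bounds}
p_1>0,\qquad p_3>0,\qquad\alpha<\tfrac Q2,\qquad s:=\alpha-p_1-p_3>0 .
\end{equation}
Let $l(x)=\Gamma(x)/\Gamma(1-x)$, let $\Upsilon_b$ be the special function of the DOZZ formula (Appendix \ref{special}), and set
\[
\UN(x)=\Upsilon_b(\tfrac x2)\Upsilon_b(\tfrac{x+Q}2),\qquad\UR(x)=\Upsilon_b(\tfrac{x+b}2)\Upsilon_b(\tfrac{x+1/b}2),\qquad\Lambda=\tfrac\mu2\,l(\tfrac{bQ}2)\,b^{-b^2}.
\]

\begin{theorem}\label{main}
Let $b\in(0,1)$ and assume \eqref{bounds}. For $\eta=\pm1$, as $\eps\to0$, $\bC_\eps^\eta(p_1,\alpha,p_3)$ converges to
\[
\mathcal C^\eta(p_1,\alpha,p_3)=\Lambda^{-s/b}\,
\frac{\UN'(0)\,\UR(2p_1)\,\UN(2\alpha)\,\UR(2p_3)}
{\prod_\pm\UN\big(\alpha\pm(p_1+\eta p_3)\big)\,\UR\big(\alpha\pm(p_1-\eta p_3)\big)} .
\]
\end{theorem}

The existence of the limit and its independence of $\varrho$ are part of the statement. We do not treat $b=1$. Nor do we treat the path integral with three Neveu--Schwarz insertions, although its predicted value appears in Corollary \ref{NS}.

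\subsection{Strategy of the proof}

A shift of $c$ reduces the problem to $\mu=1$. We use the Hamiltonian picture, as \cite{GKRV} does for Liouville theory. On $L^2(dc\otimes\mathbb P_{\varphi(0,\cdot)})\otimes\mathcal F$ write
\[
\phi(\theta)=c+i\sum_{n\ne0}\frac{a_ne^{-in\theta}+\bar a_ne^{in\theta}}n,\qquad[a_k,a_n]=[\bar a_k,\bar a_n]=k\delta_{k+n,0},\qquad a_0=\bar a_0=-i\partial_c ,
\]
where the positive modes are annihilation operators. Define the supercharges
\[
G_k=\sum_na_n\psi_{k-n}+iQk\psi_k+\oint e^{ik\theta}m\bar\psi^\eps,\qquad G=G_0,\qquad\bar G=\sum_n\bar a_n\bar\psi_{-n}-\oint m\psi^\eps .
\]
Let $N$ be the total level of the oscillators and $\Pi$ the projection on its kernel $\mathbb C^2$. Let $\mathsf S$ be the spin, that is, the unbarred level minus the barred level. We check in Section \ref{comm} that
\begin{equation}\label{susy}
H:=-\partial_c^2+N-2ib\oint m\psi^\eps\bar\psi^\eps+\oint(S_\eps m)^2=G^2+\bar G^2,\qquad\{G,\bar G\}=0,\qquad G^2-\bar G^2=\mathsf S .
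\end{equation}
Cut-offs with this property go back to Jaffe, Lesniewski and Weitsman \cite{JLW}, and the formal operator algebra to \cite{CG}.

Let $T_t=e^{-tH}$. For $\Re p>0$ and $\xi\in\mathbb C^2$ there is a solution $\Psi_p\xi$ of $(H+p^2)\Psi_p\xi=0$ which behaves like $e^{-pc}\xi$ as $c\to-\infty$ (Lemma \ref{wave}). By the Feynman--Kac formula,
\begin{equation}\label{op}
\bC_\eps(p_1,\alpha,p_3)=\Psi_{\bar p_3}^*V_\alpha^\eps(0)\Psi_{p_1}.
\end{equation}
This also defines $\bC_\eps$ for complex parameters.

\begin{proposition}\label{apriori}
The functions $\bC_\eps$ are holomorphic and locally bounded, uniformly in $\eps$, on a neighborhood in $\mathbb C^3$ of $\{\alpha\in(0,\frac Q2),\ \Re p_1>0,\ \Re p_3>0,\ \Re s>0\}$. For real $\alpha$, any subsequential limit $\bC$ satisfies $s\,\bC\to1$ as $s\downarrow0$ with $\alpha,p_1$ fixed and real, and
\begin{equation}\label{growth}
\|\bC(p_1,\alpha,p_3)\|\le C'\exp\big((4\alpha+C\Re s)\max(|\Im p_1|,|\Im p_3|)\big).
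\end{equation}
Here $C$ depends only on $b$, and $C'$ is locally bounded in $(\alpha,\Re p_1,\Re p_3)$.
\end{proposition}

Next we introduce an auxiliary function that solves a hypergeometric equation. This is Teschner's method \cite{Tes}, used for the present theory in \cite{Pog,FH} and made rigorous for GMC in \cite{KRV,Remy,RZ}. Take real parameters with
\begin{equation}\label{range}
p_0=b+\tfrac1{2b},\qquad q=p_0-\alpha_1>b,\qquad p_3>0,\qquad q+p_3<\alpha_2<\tfrac Q2 .
\end{equation}
Put $\Delta_\alpha=\frac12\alpha(Q-\alpha)$ and $\omega_i=b(\frac Q2-\alpha_i)$. Then $0<\alpha_1<\frac1{2b}$ and $0<\omega_i<\frac12$. For $z=e^{t+i\theta}$ define $U_\eps=U_\eps^++U_\eps^-\sigma$ by
\[
U_\eps(z)=\begin{cases}
e^{tp_0^2}\,\Psi_{p_3}^*V^\eps_{\alpha_2}(0)\,T_{-t}\,V^\eps_{\alpha_1}(\theta)\Psi_{p_0},&t<0,\\
e^{-tp_3^2}\,\Psi_{p_3}^*V^\eps_{\alpha_1}(\theta)\,T_t\,V^\eps_{\alpha_2}(0)\Psi_{p_0},&t>0.
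\end{cases}
\]
This is \eqref{def} with $p_1=p_0$ and one more insertion at $z$.

\begin{proposition}\label{BPZ}
The $U_\eps$ are precompact in $C^\infty(\{|z|\ne0,1\})$. Any limit $U$ as $\eps\to0$ has the same radial limits on both sides of the unit circle, away from $z=1$. Set $k=\eta p_3$ and
\[
\nu_0=\tfrac12(p_0^2-q^2),\qquad\nu_1=\Delta_{\frac1{2b}-k}-\Delta_{\alpha_1}-\Delta_{\alpha_2}.
\]
Then $u=|z|^{-2\nu_0}|1-z|^{-2\nu_1}U^\eta$ solves
\begin{equation}\label{hyp}
z(1-z)\partial_z^2u+(\sC-(\sA+\sB+1)z)\partial_zu-\sA\sB u=0,
\end{equation}
and the same equation in $\bar z$, where
\[
\sA=\tfrac b2(\alpha_2-q-k),\qquad\sB=\sA+\omega_2,\qquad\sC=1-\omega_1 .
\]
\end{proposition}

\begin{proposition}\label{fusion}
As $z\downarrow0$, uniformly in $\eps$,
\[
z^{-2\nu_0}U_\eps(z)=\bC_\eps(q,\alpha_2,p_3)+z^{2\omega_1}\kappa_\eps\,\bC_\eps(q-b,\alpha_2,p_3)\,\sigma+o(z^{2\omega_1}),
\]
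where $\kappa_\eps\to\kappa=\frac b2\,l(\frac{bQ}2)\,l(1-b\alpha_1)\,l(-\omega_1)$ as $\eps\to0$.
\end{proposition}

Section \ref{shift} deduces from these statements a shift equation of step $b$. In \cite{KRV,RZ} a second, dual shift equation completes the proof. Here \eqref{growth} takes its place, in the manner of Carlson's theorem. Proposition \ref{BPZ} is proved in Section \ref{DE}, and the other two in Appendix \ref{lemmas}.

The estimates come from three consequences of supersymmetry. First, $H$ stays nonnegative when $m$ is multiplied by any positive weight, so exponentials of the field are bounded by their free values. Second, the force exerted by the interaction is a double supercommutator of $m$. Moving the supercharges away replaces a divergent insertion by a GMC, which can be estimated by fractional moments. Third, $m$ is itself a supercommutator, so it is controlled by the energy uniformly in $c$.

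\subsection{The Neveu--Schwarz constant}

Up to a M\"obius map, the limit $z\to1$ in $U$ merges the two Ramond insertions into a Neveu--Schwarz one. The constant predicted in \cite{RS,Pog} for three Neveu--Schwarz fields then appears.

\begin{corollary}\label{NS}
Let $\alpha_1,\alpha_3<\frac1{2b}$, $\alpha_2<\frac Q2$ and $\bar\alpha=\alpha_1+\alpha_2+\alpha_3>Q$. Take $p_3=\frac1{2b}-\alpha_3$. Then $U^+_\eps$ converges in the punctured unit disk, and its limit satisfies
\[
\lim_{z\to1}|1-z|^{2(\Delta_{\alpha_1}+\Delta_{\alpha_2}-\Delta_{\alpha_3})}U^+(z)
=\Lambda^{\frac{Q-\bar\alpha}b}\frac{\UN'(0)}{\UN(\bar\alpha-Q)}\prod_{i=1}^3\frac{\UN(2\alpha_i)}{\UN(\bar\alpha-2\alpha_i)} .
\]
\end{corollary}

\section{The shift equations}\label{shift}

By Proposition \ref{apriori} and Montel's theorem, it suffices to identify an arbitrary subsequential limit $\bC$. By analyticity in $\alpha$, we may assume $\alpha=\alpha_2\in(b,\frac Q2)$. We drop this argument from the notation.

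\subsection{The shift by $b$}

\begin{proposition}
Under \eqref{range},
\begin{equation}\label{shifteq}
\tfrac b2\,l(\tfrac{bQ}2)\,l(1-b\alpha_1)\,\bC^{-\eta}(q-b,p_3)=\frac{l(\sC)}{l(\sA)l(\sB)l(\sC-\sA)l(\sC-\sB)}\,\bC^\eta(q,p_3).
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume $\alpha_1\ne\alpha_2$. Pass to a further subsequence along which $U_\eps$ converges. Let $F$ be the hypergeometric function, and set
\[
F_1=F(\sA,\sB,\sC,z),\qquad F_2=z^{1-\sC}F(1+\sA-\sC,1+\sB-\sC,2-\sC,z).
\]
The function $u$ is single-valued and $\omega_1\notin\mathbb Z$. Hence in the punctured disk
\begin{equation}\label{inside}
u=X_1|F_1|^2+X_2|F_2|^2,\qquad X_1=\bC^\eta(q,p_3),\quad X_2=\kappa\,\bC^{-\eta}(q-b,p_3),
\end{equation}
where the coefficients are read from Proposition \ref{fusion}. Since $\omega_2\notin\mathbb Z$, $u$ is likewise diagonal outside the disk, in a basis of solutions that are real on $(1,\infty)$.

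Let $\nu=\sC-\sA-\sB=\frac12+bk\in(0,1)$. Near $z=1$ use the solutions
\[
g_1=F(\sA,\sB,1-\nu,1-z),\qquad g_2=(1-z)^\nu F(\sC-\sA,\sC-\sB,1+\nu,1-z).
\]
With $z=e^{-w}$ their ratio is
\[
\zeta=w^\nu(1+d_1w+O(w^2)),\qquad d_1=\frac{\nu(\omega_2^2-\omega_1^2)}{2(1-\nu^2)}\ne0 .
\]
Let $\zeta'$ be the same function with $(-w)^\nu$ in place of $w^\nu$. The connection coefficients are real, so $u/|g_1|^2$ equals $Y_1+2Y\Re\zeta+Y_2|\zeta|^2$ inside the disk and $Y_1'+2Y'\Re\zeta'+Y_2'|\zeta'|^2$ outside.

The two expressions agree for $w=i\theta$, $\theta\downarrow0$. The orders $1,\theta^\nu,\theta^{2\nu}$ give $Y_1=Y_1'$, $Y=Y'$ and $Y_2=Y_2'$. The order $\theta^{1+\nu}$ gives $d_1\sin(\frac{\pi\nu}2)(Y+Y')=0$. Thus $Y=0$. By the connection formulas \eqref{conn} this means
\begin{equation}\label{XY}
X_2=\frac{l(\sC)l(\sC-1)}{l(\sA)l(\sB)l(\sC-\sA)l(\sC-\sB)}X_1,\qquad\text{and then}\qquad Y_1=\frac{l(\sC)l(\nu)}{l(\sC-\sA)l(\sC-\sB)}X_1 .
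\end{equation}
Since $\sC-1=-\omega_1$, the first identity is \eqref{shifteq}.
\end{proof}

\subsection{Solving the shift equation}

\begin{proof}[Proof of Theorem \ref{main}]
In Appendix \ref{special} we check that $\mathcal C^\eta$ satisfies \eqref{shifteq}, and that it has no zero or pole when $\Re p_1,\Re p_3,\Re s>0$. So $R^\eta=\bC^\eta/\mathcal C^\eta$ is holomorphic there. For real arguments $\bC(p_1,p_3)=\bC(p_3,p_1)^*$. By analytic continuation,
\[
R^\eta(p_1+b,p_3)=R^{-\eta}(p_1,p_3)=R^\eta(p_1,p_3+b)\qquad\text{if }\Re(p_1+p_3)<\alpha-b .
\]
We also check in Appendix \ref{special} that $1/\mathcal C^\eta$ grows at most polynomially when $\Im p_1=\pm\Im p_3$. In these two directions $R^\eta$ therefore obeys \eqref{growth}, up to a polynomial factor. Note that
\begin{equation}\label{type}
4\alpha<2Q<4/b<2\pi/b .
\end{equation}

Fix a real $\Sigma\in(b,\alpha)$ close to $\alpha$. The function $x\mapsto R^\eta(x,\Sigma-x)$ is $b$-periodic on a strip of width $\Sigma>b$, so it extends to an entire periodic function. By \eqref{growth} and \eqref{type} its exponential type is less than $2\pi/b$. Hence it is constant. By analyticity, $R^\eta$ depends only on $x=p_1+p_3$.

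We now have $R^\eta(x+b)=R^{-\eta}(x)$ on a strip of width $\alpha>b$. So $R^\eta$ is entire, $2b$-periodic and of exponential type, which makes it a Laurent polynomial in $e^{i\pi x/b}$. Apply \eqref{growth} with $p_1=p_3=x/2$, on a vertical line close to $\Re x=\alpha$. The growth rate there is less than $\pi/b$, so $R^+=R^-$ is a constant. Both $s\,\bC^+$ and $s\,\mathcal C^+$ tend to $1$ as $s\downarrow0$, so the constant is $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{NS}]
The assumptions are equivalent to \eqref{range}. By \eqref{inside} and Theorem \ref{main}, all subsequential limits agree in the disk. The limit at $z=1$ is $Y_1$ in \eqref{XY}, which is evaluated in Appendix \ref{special}.
\end{proof}

\section{Proof of the differential equations}\label{DE}

We use the following notation here and in Appendix \ref{lemmas}. A vector $v$ has \emph{order} $\beta$ if
\[
\|v\|_\beta:=\sup_{n\in\mathbb Z}e^{\beta n}\|\mathbf 1_{[n,n+1)}(c)v\|<\infty .
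\]
For an operator $X$, we write $X=O_\alpha(\varkappa)$ if for all real $\beta$ and all $\tau>0$
\[
\|e^{(\beta-\alpha)c}\,T_\tau XT_\tau\,e^{-\beta c}\|\le C_{\beta,\tau}\,\varkappa .
\]
Using this for $\beta\pm1$ gives $\|T_\tau XT_\tau v\|_{\beta-\alpha}\le C\varkappa\|v\|_\beta$. Constants do not depend on $\eps$ or $r$ unless this is indicated, and ``uniformly'' means uniformly in $\eps$. We put $M=\oint m$. Domains are discussed in Section \ref{reminder}.

\subsection{Commutation relations}\label{comm}

Let $j=\sum a_ne^{-in\theta}$ and $\bar j=\sum\bar a_ne^{in\theta}$, so that $\phi'=j-\bar j$. Define $\psi^{r,k}$ and $j^{r,k}$ like $\psi^r$ and $j^r=S_rj$, but with multiplier $\varrho(r(n-k))$. In a normal product ${:}a_nV{:}$, positive modes stand on the right, negative modes on the left, and $a_0$ is symmetrized.

\begin{lemma}\label{alg}
Let $V=V_\alpha^r(\theta)$, and let $k=0$, or $k=\pm1$ and $r\le\frac14$. Then
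\[
[G_k,V]=-i\alpha e^{ik\theta}\psi^{r,k}V,\qquad\{G_k,\psi^rV\}=e^{ik\theta}\big({:}j^rV{:}+ik(Q-\alpha)V+\mathcal E_k\big),
\]
where $\mathcal E_k=2\,{:}(j^{r,k}-j^r)V{:}-\{G,(\psi^{r,k}-\psi^r)V\}$.
\end{lemma}

\begin{proof}
The term of $G_k$ containing $m$ does not contribute, and we may take $\theta=0$. The first identity follows from $[a_n,V]=-i\alpha\varrho(rn)V$. Set $\varrho_n=\varrho(rn)\varrho(r(n-k))$. The Leibniz rule gives
\[
\{G_k,\psi^rV\}+\{G,\psi^{r,k}V\}=\Big(2j^{r,k}+iQk+i\alpha\sum_n\varrho_n\Big)V .
\]
Normal ordering the current turns the last sum into $-\sum_n{\rm sgn}(n)\varrho_n$. This equals $-k$, by the symmetry $n\mapsto k-n$.
\end{proof}

The first identity yields
\[
G^2=\tfrac12a_0^2+\sum_{n\ge1}(a_{-n}a_n+n\psi_{-n}\psi_n)-ib\oint m\psi^\eps\bar\psi^\eps+\tfrac12\oint(S_\eps m)^2,
\]
and $\bar G^2$ has the same interaction terms. This computation remains valid if $m$ is multiplied by a positive function of $\theta$. Next take $\alpha=b$ and $r=\eps$. Since ${:}(j^\eps-\bar j^\eps)m{:}=m'/b$ and $Q-b=1/b$,
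\begin{equation}\label{anomaly}
\{G_k,\bar G\}=-\oint e^{ik\theta}\Big(\frac{m'+ikm}b+\mathcal E_k\Big)=-\oint e^{ik\theta}\mathcal E_k .
\end{equation}
As $\mathcal E_0=0$, this proves \eqref{susy}. In particular $G$ and $\bar G$ commute with $T_t$.

Put $K=G_{-1}$. We have $\|\psi^{r,k}-\psi^r\|\le Cr^{1/2}$, so Lemma \ref{small}(ii) gives $\mathcal E_k=O_\alpha(r^\gamma)$ for some $\gamma>0$, whenever $0<\alpha<\frac Q2$ and $\eps\le r\le\frac14$. Hence
\begin{equation}\label{primary}
[K,V]=e^{-i\theta}[G,V]+O_\alpha(r^\gamma),\qquad\{K,[G,V]\}=e^{-i\theta}\big([G^2,V]-2\Delta_\alpha V\big)+O_\alpha(r^\gamma).
\end{equation}
The condition $b<1$ says that $b<\frac Q2$, so the same bound applies in \eqref{anomaly}. From $H=2\bar G^2+\mathsf S$ and $[\mathsf S,K]=K$ we get
\begin{equation}\label{conserved}
[H,K]=K+2[\bar G,\{K,\bar G\}]=K+O_b(\eps^\gamma).
\end{equation}

\subsection{The Ward identities}

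\begin{lemma}\label{ward}
The following hold as $\eps\to0$.
\begin{enumerate}
\item[(i)] Fix $r,t,\tau>0$, and let each of $X,X'$ be $1$, some $V^r_\alpha(\theta)$, or some $[G,V_\alpha^r(\theta)]$. Then $T_\tau X'(KT_t-e^tT_tK)XT_\tau\to0$ in the corresponding weighted operator norms.
\item[(ii)] For $p>0$, $\|T_1K^*\Psi_p\|_p\to0$.
\item[(iii)] With $\lambda=b-\frac1{2b}$, $\|T_1(GK\Psi_{p_0}-i\lambda K\Psi_{p_0}\psi_0)\|_{p_0-b}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We first show that $\{K,K^*\}\le C(H+1)$. The difference $\{K,K^*\}-2G^2$ is the sum of a constant, of the two terms $-ib\oint m(\psi^{\eps,\pm1}-\psi^\eps)\bar\psi^\eps$, and of
\[
\sum_n\big(\varrho(\eps(n-1))^2-\varrho(\eps n)^2\big)\Big|\oint e^{in\theta}m\Big|^2 .
\]
The two fermionic terms are bounded by $CM$. The sum is at most $C\eps M^2$, as one sees by pairing $n$ with $-n$. Now $M\le C(H+1)$ by \eqref{BPS}, and $H\ge M^2-CM/\eps$ by \eqref{susy}. This proves the claim. Since $[K,e^{\beta c}]=-i\beta\psi_{-1}e^{\beta c}$, the operators $KT_u$ and $T_uK$ are bounded and continuous in $u>0$ in all weighted norms, uniformly.

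We next show that $(T_u-1)XT_\tau\to0$ as $u\to0$, uniformly. Let $V=V_\alpha^r(\theta)$ and $v=e^{(\beta-\alpha)c}VT_\tau e^{-\beta c}v_0$ with $\|v_0\|\le1$. By Lemmas \ref{alg} and \ref{gauss}, $\|(H+1)^{1/2}v\|\le C_r$. Moreover
\[
\bar G\psi^rv=-\psi^r\bar Gv-(S_rS_\eps m)v,\qquad|S_rS_\eps m|\le C_rM .
\]
Applying \eqref{BPS} on dyadic spectral bands gives $\|M^{1/2}(H+1)^{-1/3}\|\le C$. Thus $(H+1)^{-1/3}\bar G\psi^rv$ is bounded. So is $|\mathsf S|^{1/2}\psi^rv$, because $|\mathsf S|\le H$ and $\psi^r$ changes the spin by at most $1/r$. Using $H=2\bar G^2+\mathsf S$ we obtain $\|(H+1)^{1/6}\psi^rv\|\le C_r$. Finally $\|e^{\beta c}T_ue^{-\beta c}-T_u\|\le C\sqrt u$, by \eqref{davies} and Cauchy's formula in $\beta$. The claim follows, and so does its adjoint.

Consequently $u\mapsto e^uT_\tau X'T_uKT_{t-u}XT_\tau$ is equicontinuous on $[0,t]$. By \eqref{conserved} its derivative tends to $0$ on compact subsets of $(0,t)$. This proves (i).

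(ii) By \eqref{conserved}, $(H+p^2+1)T_1K^*\Psi_p\to0$ in the norm $\|\cdot\|_p$. The resolvent at $p^2+1$ is bounded in this norm by Lemma \ref{wave}.

(iii) At fixed $\eps$, the coefficients of $e^{-pc}$ in $K\Psi_p$ and $GK\Psi_p$ are those of the free theory, namely
\[
a_{-1}\psi_0+i(p-Q)\psi_{-1}\qquad\text{and}\qquad i(\tfrac32p-Q)a_{-1}+(1+p(p-Q))\psi_{-1}\psi_0 .
\]
For $p=p_0$ they cancel in $\mathcal N=T_1(GK\Psi_{p_0}-i\lambda K\Psi_{p_0}\psi_0)$. So $\mathcal N$ has order less than $p_0$, and it has spin $1$. By \eqref{conserved}, $(H-1+p_0^2)\mathcal N\to0$ in the norm $\|\cdot\|_{p_0-b}$. On vectors of spin $1$ we have $H-1\ge0$, so Lemma \ref{wave} inverts $H-1+p_0^2$ boundedly in all orders in $(0,p_0)$.
\end{proof}

The use of the asymptotics at $c=-\infty$ to identify descendant states follows \cite{BGKRV}.

\subsection{Proof of Proposition \ref{BPZ}}

Off the unit circle the two insertions are separated by a factor $T_t$, and derivatives in $z$ only add supercharges. Lemmas \ref{wave}, \ref{gauss} and \ref{wall} then bound all derivatives of $U_\eps$ uniformly, since $q+p_3<\alpha_2$.

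By Lemma \ref{small}(iii), replacing both $V^\eps_{\alpha_i}$ by $V^r_{\alpha_i}$ changes $U_\eps$ by $O(r^\gamma)$ near any point $z\ne1$ of the circle. For fixed $r$ the two operators commute at equal times, and the radial limits are uniform by the proof of Lemma \ref{ward}(i). So the radial limits of $U$ agree.

We now derive the equation. Write $p=p_0$ and $\Delta_i=\Delta_{\alpha_i}$. Let $V_i$ be the insertion of weight $\alpha_i$ at $z_i$, where $|z_1|\ne|z_2|$, and let $\partial_i=z_i\partial_{z_i}$. Then $[G^2,V_i]=\partial_iV_i$. Let $\sd$ and $\sd'$ be the supercommutators with $-i\sqrt2G$ and $D'=-i\sqrt2K$, and put $\tilde V_i=\sd V_i$. In the limit $\eps\to0$ followed by $r\to0$, Lemma \ref{ward}(i) and \eqref{primary} allow us to use the Leibniz rule inside correlation functions, with
\[
\sd\tilde V_i=-2\partial_iV_i,\qquad\sd'V_i=z_i^{-1}\tilde V_i,\qquad\sd'\tilde V_i=-2z_i^{-1}(\partial_i-2\Delta_i)V_i .
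\]
By Lemma \ref{small}(ii), the resulting correlation functions are also the limits of those with $r=\eps$.

Let $\sg=\sqrt2\psi_0$, acting on $\mathbb C^2$. For a time-ordered product $X$ of parity $(-1)^X$, let $\la X\ra$ be the component of $\lim\Psi_{p_3}^*X\Psi_p$ on which conjugation by $\sg$ acts as $\eta$. Since $G\Psi_p=ip\Psi_p\psi_0$,
\begin{equation}\label{W1}
\la\sd X\ra=-\big(k+(-1)^Xp\big)\la X\ra\sg .
\end{equation}
Lemma \ref{ward}(ii) gives $\la\sd'X\ra=-(-1)^X\la XD'\ra$. Lemma \ref{ward}(iii) gives $\la(\sd X)D'\ra=-(k+(-1)^X\lambda)\la XD'\ra\sg$. Combining them,
\begin{equation}\label{W2}
\la\sd'\sd X\ra=\big(k+(-1)^X\lambda\big)\la\sd'X\ra\sg .
\end{equation}

Write $U=\la V_2V_1\ra$, $W\sg=\la V_2\tilde V_1\ra$, $W_2\sg=\la\tilde V_2V_1\ra$ and $W_{21}=\la\tilde V_2\tilde V_1\ra$. On all four, $\partial_1+\partial_2$ acts as $\frac12(p^2-k^2)$. By \eqref{W1},
\[
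W_2=-W-(k+p)U,\qquad W_{21}=2\partial_1U+(p-k)W .
\]
Taking $X=V_2V_1$ and $X=V_2\tilde V_1$ in \eqref{W2} gives
\begin{align*}
0={}&z_1^{-1}\big[(4\Delta_1-2\partial_1)U-W_{21}-(k+\lambda)W\big]+z_2^{-1}\big[(4\Delta_2-2\partial_2)U+W_{21}-(k+\lambda)W_2\big],\\
0={}&z_1^{-1}\big[(2\partial_1-4\Delta_1)(W_2+(k-\lambda)U)-2(\partial_1-1)W\big]\\
&+z_2^{-1}\big[(4\Delta_2-2\partial_2)W-2\partial_1W_2-(k-\lambda)W_{21}\big].
\end{align*}
Set $z_2=1$, $z_1=z$, $\partial=\partial_1$ and $d_0=4\Delta_2+(k+p)(2k-1/b)$. Using $p+\lambda=2b$ and $p-\lambda=1/b$, we arrive at
\begin{align*}
(1-z)(4\partial U+2bW)&=(4\Delta_1+d_0z)\,U,\\
(1-z)(4\partial W+4b\,\partial U)&=8b\Delta_1U+\big(4\Delta_1+2+(d_0-4bk)z\big)W .
\end{align*}
Eliminating $W$ gives a second order Fuchsian equation for $U$, singular only at $0,1,\infty$. Its exponents are $\nu_0$ and $\nu_0+\omega_1$ at $0$, and $\nu_1$ and $\nu_1+\frac12+bk$ at $1$. At infinity its solutions behave like $z^{\nu_0+\nu_1-\sA}$ and $z^{\nu_0+\nu_1-\sB}$. Such an equation is determined by its exponents, so it is equivalent to \eqref{hyp}.

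Finally, consider the reflection $\theta\mapsto-\theta$, with $\psi_n\mapsto\bar\psi_n$ and $\bar\psi_n\mapsto-\psi_n$. It preserves $H$ and $\sigma$. Hence $U(z)=U(\bar z)$, which gives the equation in $\bar z$. \qed

\appendix

\section{Proof of the lemmas}\label{lemmas}

From Section \ref{DE} this appendix uses only the notation and the exact identities for $G$ and $\bar G$.

\subsection{Reminders and first bounds}\label{reminder}

At fixed $\eps$ only the modes $|n|<1/\eps$ interact. On vectors with finitely many excited modes, $H$ is a finite-dimensional matrix Schr\"odinger operator. Its potential is smooth and is at least the harmonic potential plus $\frac12M^2-C_\eps$, where $M\ge e^{bc}/C_\eps$. So $H$ is essentially self-adjoint on test functions. By the Feynman--Kac formula and elliptic regularity, $T_t$ maps such a vector of finite order to a smooth one. Together with its derivatives, the image decays faster than any exponential in the oscillator variables and as $c\to+\infty$. All commutators are computed on such vectors.

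Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. We can write
\[
H=-\partial_c^2+N+e^{bc}\mathcal Y+e^{2bc}\mathcal Y',
\]
with $\mathcal Y,\mathcal Y'$ independent of $c$. Say that $v$ has \emph{leading coefficient} $\zeta$ in order $\beta$ if $v-\chi(c)e^{-\beta c}\zeta$ has order less than $\beta$. By Duhamel's formula, $T_tv$ then has leading coefficient $e^{t(\beta^2-N)}\zeta$. No uniformity in $\eps$ is claimed in these two paragraphs.

For a real function $w(c)$ we have
\begin{equation}\label{IMS}
\|Gwv\|^2+\|\bar Gwv\|^2=\la wv,Hwv\ra=\Re\la w^2v,Hv\ra+\|w'v\|^2 .
\end{equation}
It follows that for Lipschitz $g(c)$,
\begin{equation}\label{davies}
\|e^gT_te^{-g}\|\le e^{t\|g'\|_\infty^2}.
\end{equation}
For a real trigonometric polynomial $f$ we have $\{G,\oint f\bar\psi\}=\oint mS_\eps f$. Hence
\begin{equation}\label{BPS}
\Big\la v,\Big(\oint mS_\eps f\Big)v\Big\ra\le\Big(2\oint f^2\Big)^{1/2}\|v\|\,\|Gv\| .
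\end{equation}
We also use finite propagation speed for the wave equation: $\cos(u\sqrt H)$ moves supports in $c$ by at most $|u|$. This is classical for Schr\"odinger operators, and it follows from \eqref{davies} by \cite{Sik}.

\begin{lemma}\label{wave}
Let $\beta>0$. Then $\|T_tv\|_\beta\le Ce^{t\beta^2}\|v\|_\beta$, and $H+p^2$ has a uniformly bounded inverse for $\|\cdot\|_\beta$ if $\Re p>\beta$. The same holds for $H-1$ on vectors of spin $1$. Multiplication by $G$ or $\bar G$ on either side preserves the relation $X=O_\alpha(\varkappa)$.

For $\Re p>0$ there is a unique solution $\Psi_p$ of $(H+p^2)\Psi_p=0$ such that $\Psi_p-e^{-pc}$ has order less than $\Re p$. It is holomorphic in $p$, it has spin $0$, and $G\Psi_p=ip\Psi_p\psi_0$. Moreover $\|\Psi_p\|_{\Re p}\le C$, with $C$ depending only on $\Re p$, locally uniformly. For real $p$, $\Psi_p=\lim_{t\to\infty}e^{-tp^2}T_te^{-pc}$.
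\end{lemma}

\begin{proof}
For $\beta>0$, $\|v\|_\beta$ is equivalent to $\sup_Le^{\beta L}\|\mathbf 1_{c>L}v\|$. Since $H\ge0$, $\cos(u\sqrt H)$ is a contraction, so its norm in the latter space is at most $e^{\beta|u|}$. Now use
\[
T_t=\int_0^\infty\frac{e^{-u^2/4t}}{\sqrt{\pi t}}\cos(u\sqrt H)\,du,\qquad(H+p^2)^{-1}=\frac1p\int_0^\infty e^{-pu}\cos(u\sqrt H)\,du .
\]
Differentiating the first formula bounds $HT_t$ in weighted $L^2$ spaces. Then \eqref{IMS} bounds $GT_t$ and $\bar GT_t$.

The vector $f=(H+p^2)\chi e^{-pc}$ has every order $\ge\Re p-b$. So $\Psi_p=\chi e^{-pc}-(H+p^2)^{-1}f$ is a solution. It is unique by invertibility, and uniqueness gives the spin and the action of $G$. Since $\Psi_p-e^{-pc}$ has lower order, we get the last formula of the lemma, and also
\[
\Psi_p=\lim_{u\to\infty}2e^{-pu}\cos(u\sqrt H)e^{-pc}.
\]
This gives the uniform bound.
\end{proof}

\subsection{Gaussian domination}

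The next lemma replaces the Girsanov theorem and the bound $e^{-\text{GMC}}\le1$ of the bosonic theory. Inequality \eqref{phibound} is a sharp version of the $\phi$-bounds of constructive field theory \cite{GJ}. For points $x_i=(t_i,\theta_i)$ at bounded distance and scales $r_i$, put
\[
\mathcal G_{ij}=\E[\varphi^{r_i}(x_i)\varphi^{r_j}(x_j)]=-2\ln\big(|x_i-x_j|+r_i\vee r_j\big)+O(1).
\]

\begin{lemma}\label{gauss}
Let $t_1\le\dots\le t_n$. Let $X_i=B_iV^{r_i}_{\alpha_i}(\theta_i)$, with $\alpha_i$ real and $B_i$ bounded and commuting with $\phi$. Put $a=\sum\alpha_i$ and $A=\sum|\alpha_i|$. Then
\begin{multline*}
\|e^{(\beta-a)c}T_\tau X_nT_{t_n-t_{n-1}}\cdots T_{t_2-t_1}X_1T_\tau e^{-\beta c}\|\\
\le\prod_i\|B_i\|\,\prod_{i<j}e^{\alpha_i\alpha_j\mathcal G_{ij}}\,\exp\Big(\frac{2A^2}\tau+(|\beta|+A)^2(2\tau+t_n-t_1)\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $g$ be a real trigonometric polynomial of mean zero, with coefficients $g_l$. Translate $\phi$ unitarily by the function $h$ with coefficients $2g_l/l^2$. This turns $H-\oint g\phi$ into $H_h-\sum|g_l|^2/l^2$, where $H_h$ is $H$ with $m$ replaced by $e^{bS_\eps h}m$. By Section \ref{comm}, $H_h$ is again a sum of squares. Thus
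\begin{equation}\label{phibound}
H-\oint g\phi\ge-\sum_{l\ne0}|g_l|^2/l^2 .
\end{equation}

Let $f(t)$ be a real trigonometric polynomial whose mean does not depend on $t$. The symmetric part of $e^{\oint f\phi}He^{-\oint f\phi}$ is $H-\oint f^2$. By \eqref{phibound},
\[
\frac d{dt}\ln\|e^{\oint f(t)\phi}T_tv\|\le f_0^2+\sum_{l\ne0}\big(|f_l|^2+|\dot f_l|^2/l^2\big).
\]
We apply this between the insertions, and let $f$ jump at $t_i$ so as to absorb $e^{\alpha_i\phi^{r_i}(\theta_i)}$. The mean $f_0$ starts at $\beta$ and ends at $\beta-a$. For $l\ne0$ take
\[
f_l(t)=-\tfrac12\sum_i\alpha_i\varrho(r_il)e^{-il\theta_i}\,{\rm sgn}(t-t_i)\,e^{-|l||t-t_i|}.
\]
Over the whole line this costs $\frac12\sum_{i,j}\alpha_i\alpha_j\mathcal G_{ij}$. The diagonal terms cancel the normalizations of the $V$'s.

On the two outer intervals, replace the exponential profile by the hyperbolic sine that vanishes at distance $\tau$. Since $|f_l|\le A/2$, the extra cost is at most $A^2\sum_{l\ge1}(\coth l\tau-1)/l\le\pi^2A^2/(6\tau)$.
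\end{proof}

\subsection{The equation of motion and the region $c\to+\infty$}

The derivative of the interaction with respect to $\phi^\eps(\theta)$ is
\begin{equation}\label{T}
\cT(\theta)=2b\,m\,\big(S_\eps^2m-ib\psi^\eps\bar\psi^\eps\big)=2i\{G,[\bar G,m(\theta)]\}.
\end{equation}
The second expression shows that $\cT(\theta)=O_b(1)$. Writing $\cT[f]=\oint f\cT$, we have
\[
[\partial_c,H]=\cT[1],\qquad[H,a_n]=-na_n+i\varrho(\eps n)\cT[e^{in\theta}].
\]

Let $\eps\le r\le1$. Call $h$ \emph{admissible} if $h_n=rg(rn)$, where $g$ is supported in $\frac14\le|x|\le2$ and its derivatives are bounded independently of $r$ and $\eps$. Put $a(h)=\sum_{n>0}h_na_n$, and define $\bar a(h)$ and $\psi(h)$ likewise. Duhamel's formula gives
\begin{equation}\label{duhamel}
a(h)T_u=T_u\sum_{n>0}h_ne^{-nu}a_n+\int_0^uT_t\,\cT[k_t]\,T_{u-t}\,dt,\qquad k_t(\theta)=i\sum_{n>0}h_n\varrho(\eps n)e^{-nt+in\theta}.
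\end{equation}
Summation by parts shows $|k_t(\theta)|\le C_J(1+|x|/r)^{-J}$ for every $J$, where $x=(t,\theta)$. Since $a_n=\{G,\psi_n\}$, the first term of \eqref{duhamel} is $O_0(e^{-u/4r})$.

Let $V=V^r_\alpha(0)$. With the admissible sequence $h_n=ir\varrho'(rn)$,
\begin{equation}\label{scale}
r\partial_rV=\alpha V\big(a(h)+\bar a(h)\big)+\alpha\big(a(h)+\bar a(h)\big)^*V .
\end{equation}
By taking adjoints and reflecting, it will always suffice to estimate $Va(h)$. We split $V$ into $V\chi(Z)$ and $V(1-\chi(Z))$, where $Z=\phi^r(0)-\lambda\ln\frac1r$ for a threshold $\lambda$. For real $\delta$,
\begin{equation}\label{tilt}
V_\alpha^re^{\delta Z}\asymp r^{\delta(\lambda-2\alpha-\delta)}V^r_{\alpha+\delta}.
\end{equation}
The part $F=V(1-\chi(Z))$ and its derivatives in $\phi^r(0)$ are bounded multiples of \eqref{tilt}, for any $\delta\ge0$. We have
\begin{equation}\label{heavy}
Fa(h)=\{G,F\psi(h)\}-[G,F]\psi(h),\qquad[G,F]=-i\psi^rF',
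\end{equation}
with $\|\psi(h)\|\le Cr^{1/2}$ and $\|\psi^r\|\le Cr^{-1/2}$. So Lemma \ref{gauss} gives
\begin{equation}\label{heavy2}
V(1-\chi(Z))a(h)=O_{\alpha+\delta}(r^{\delta(\lambda-2\alpha-\delta)}).
\end{equation}

\begin{lemma}\label{wall}
We have $H\ge c_+^2/C-C$. For $\tau>0$, $T_\tau$ maps order $\beta$ to any larger order, uniformly. Likewise $X=O_{\alpha'}(\varkappa)$ implies $X=O_\alpha(\varkappa)$ for $\alpha\le\alpha'$. For $\delta>0$,
\[
\|\Psi_p\|_{\Re p+\delta}\le C'e^{C\delta|p|},
\]
where $C$ depends only on $b$ and $C'$ is locally bounded in $(\Re p,\delta)$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector in the spectral subspace $\{H\le E\}$, $E\ge1$, and put $\tau=E^{-1/2}$. Then $v=T_\tau v'$ with $\|v'\|\le e^{\sqrt E}$. We write $\Theta$ for quantities of the form $e^{C\sqrt E}$. For $L\ge0$ set
\[
\hat V_\alpha^r=e^{-\alpha c}V_\alpha^r,\qquad w=1-\chi(c-L),\qquad f^r(\alpha)=\Big\la v,w\oint\hat V^r_\alpha\,v\Big\ra .
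\]
Lemma \ref{gauss} gives $f^r(\alpha)\le\Theta$ for $|\alpha|\le1$, and \eqref{BPS} gives $f^\eps(b)\le\Theta e^{-bL}$. We shall transfer this decay from $\alpha=b$ to $\alpha=0$.

\medskip\noindent$\diamond$ \emph{Step 1: for some $\gamma>0$, all $\alpha\in[0,b]$ and all $L$, $|f^r(\alpha)-f^\eps(\alpha)|\le\Theta r^\gamma$.}

We use \eqref{scale}, rotated to each $\theta$. Since $b<1$ we can choose $\lambda\in(2b,Q)$. In $Z$ we put $\varphi^r$ in place of $\phi^r$, so that no power of $e^c$ appears. By \eqref{heavy}, the part with $1-\chi(Z)$ contributes at most $\Theta r^\gamma$.

For $F_\theta=w\hat V^r_\alpha(\theta)\chi(Z)$ we use \eqref{duhamel} with $u=\tau$. The first term contributes at most $\Theta r^{-C}e^{-\tau/4r}\le\Theta r$. We have $F_\theta^2\le Cr^{\alpha^2-\alpha\lambda}\hat V^r_\alpha(\theta)$, and the same bound for the first derivatives of $F_\theta$. Therefore
\[
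\|(H+1)^{1/2}F_\theta v\|\le\Theta r^{-1/2}\mathsf a,\qquad\mathsf a=r^{(\alpha^2-\alpha\lambda)/2}.
\]
By \eqref{T}, the integrand in \eqref{duhamel} gives four terms of the form
\[
\Big\la v_1,\Big(\oint k_t(\cdot-\theta)\,m\Big)v_2\Big\ra,\qquad v_1=\Gamma T_tF_\theta v,\quad v_2=\Gamma'e^{tH}v,
\]
where $\Gamma,\Gamma'$ are products of at most two supercharges. Using two shifted Fej\'er kernels, bound $|k_t|$ by $(1+t/r)^{-2}g$. Here $g\ge0$ is a trigonometric polynomial of degree at most $1/(2r)$, with $\oint g+\oint g^2\le Cr$. Put $M_\theta=\oint g(\cdot-\theta)m$. By \eqref{BPS} and the spectral theorem,
\[
\la v_1,M_\theta v_1\ra\le\Theta\,r^{1/2}\,t^{-3/2}\,r^{-1}\mathsf a^2,\qquad\oint\la v_2,M_\theta v_2\ra\le\Theta r .
\]
Apply Cauchy--Schwarz, average over $\theta$ and integrate over $t$. The result is at most $\Theta\,\mathsf a\,r^{1/2}$. Finally $\mathsf a^2r\le r^{b(Q-\lambda)}$. Integrating against $dr/r$ completes Step 1.

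\medskip\noindent$\diamond$ \emph{Step 2: from $\alpha=b$ to $\alpha=0$.}

Choose an integer $n$ such that $d=b/n$ satisfies $d^2\le\gamma/4$. By Cauchy--Schwarz,
\[
f^r(\alpha-d)^2\le Cr^{-2d^2}f^r(\alpha)f^r(\alpha-2d).
\]
Suppose $f^\eps(\alpha)\le\Theta x$ with $x\le1$, and take $r=\eps\vee x^{1/\gamma}$. If $r>\eps$, Step 1 allows us to exchange $f^r$ and $f^\eps$ at cost $\Theta x$. In both cases we get $f^\eps(\alpha-d)\le\Theta x^{1/4}$. After $n$ steps,
\[
\la v,wv\ra=f^\eps(0)\le\exp(C\sqrt E-4^{-n}bL).
\]

\medskip\noindent$\diamond$ \emph{Step 3: conclusion.}

For large $L$, and $E$ a small multiple of $L^2$, we obtain $\|\mathbf 1_{c>L+1}\mathbf 1_{H\le E}\|\le\frac12$. So $H\ge\frac34E$ on vectors supported in $\{c>L+1\}$. A dyadic partition of unity and \eqref{IMS} give $H\ge c_+^2/C-C$.

By this bound and \eqref{IMS}, the logarithmic derivative of $\|e^{\beta c+Jtc_+}T_tv\|$ is bounded above, for every fixed $J$. This gives the statements on orders.

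Finally apply \eqref{IMS} to $\Psi_p$, with the weight $(1-\chi(c-L))e^{\beta c}$, where $\beta=\Re p+\delta$ and $L=C(1+|p|+\beta)$. The weighted norm is at most $C'e^{\beta L}\|\mathbf 1_{[L,L+1]}\Psi_p\|\le C'e^{\delta L}$. For $c\le L+1$ use Lemma \ref{wave}.
\end{proof}

\subsection{Estimates at small scales}

\begin{lemma}\label{small}
Let $\alpha,\alpha'\in(0,\frac Q2)$, $\eps\le r\le1$, and let $h$ be admissible. Fix $u\in(0,1]$.
\begin{enumerate}
\item[(i)] For $0<\delta\le b$,
\[
\int_0^uV_\alpha^r(0)\,T_t\,\cT[k_t]\,T_{u-t}\,dt=O_{\alpha+\delta}\big(r^{\delta(Q-2\alpha-\delta)}\big).
\]
\item[(ii)] For some $\gamma>0$, both $V_\alpha^r(0)a(h)$ and $V_\alpha^r-V_\alpha^\eps$ are $O_{\Re\alpha}(r^\gamma)$. This holds locally uniformly for $\alpha$ in a complex neighborhood of $(0,\frac Q2)$.
\item[(iii)] Uniformly for $t\in[0,1]$ and $\theta$ away from $0$,
\[
V^r_{\alpha'}(\theta)T_tV^r_\alpha(0)-V^\eps_{\alpha'}(\theta)T_tV^\eps_\alpha(0)=O_{\alpha+\alpha'}(r^\gamma).
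\]
\item[(iv)] Let $F=F(\phi^r(0))$, where $|F^{(i)}(y)|\le e^{ay}$ for $i\le2$ and some real $a$. Then $FT_t\cT(\theta)$ and $\cT(\theta)T_tF$ are $O_{a+b}(C_r\,g(t))$ for $t\in(0,1]$, with $g$ integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $\lambda=Q$ in $Z$. For the part $V(1-\chi(Z))$, read \eqref{duhamel} backwards and use \eqref{heavy2}.

For $F=V\chi(Z)$, expand $\cT$ by \eqref{T} and move both supercharges outwards, across $F$. We obtain terms $\tilde FT_tm(\theta)$, multiplied on the outside by supercharges. Here $\tilde F$ is one of
\[
F,\qquad\psi^rF',\qquad\bar\psi^rF',\qquad\psi^r\bar\psi^rF'',\qquad F'\,(S_rS_\eps m)(0).
\]
So each term has $J=1$ factor $m$ and fermions of norm at most $C/r$, or $J=2$ factors $m$ and no fermion. Since $\delta-Jb\le0$, we may write $F$ and its derivatives as bounded multiples of $Ve^{(\delta-Jb)Z}$. Apply \eqref{tilt} and Lemma \ref{gauss}.

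The kernels decay rapidly beyond distance $r$. The singularity $|x-y|^{-2b^2}$ between two factors $m$ is integrable in $x\in\mathbb R^2$, because $b<1$. After rescaling by $r$, the bound is therefore a constant times $r$ to the power
\[
J+(\delta-Jb)(Q-2\alpha-\delta+Jb)-2Jb(\alpha+\delta-Jb)-J(J-1)b^2=\delta(Q-2\alpha-\delta).
\]
The total weight of the exponentials is $\alpha+\delta$.

(iv) The same expansion applies, without truncation. It gives $g(t)=1+\oint|(t,\theta)|^{-2b^2}$. The terms of weight $a+2b$ are absorbed by Lemma \ref{wall}.

(ii) Take $\delta$ small in (i), and use \eqref{duhamel}, \eqref{scale} and Lemma \ref{wall}. An imaginary part of $\alpha$ multiplies $V$ by a function of $\phi^r(0)$ which is $O(r^{-(\Im\alpha)^2})$ together with its derivatives.

(iii) Differentiate in $r$. We must bound the product in which $V^r_\alpha$ is replaced by $V_\alpha^ra(h)$, with the other insertion standing on either side. Split both insertions with threshold $Q$. If either carries the factor $1-\chi$, use \eqref{heavy} and \eqref{tilt}. Moving $G$ across the other insertion costs $r^{-1/2}$, which is compensated by $\|\psi(h)\|$.

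If both carry the factor $\chi$, move $a(h)$ to the right by \eqref{duhamel}. Its commutator with the other insertion is smaller than any power of $r$, since the two points are at a fixed distance. Then argue as in (i), moving the supercharges across both insertions. Each supercharge again costs at most $r^{-1/2}$. The only new term has $(S_rS_\eps m)(\theta)$ next to the second insertion. There we use \eqref{tilt} with exponent $-b$, which produces the factor
\[
r^{-b(Q-2\alpha'+b)}\,r^{-2b(\alpha'-b)}=r^{-1}.
\]
This is the cost of two fermions, so the bound of (i) persists.
\end{proof}

\subsection{The region $c\to-\infty$ and the fusion estimate}

A \emph{word} is a vector $v=T_{t_n}X_n\cdots T_{t_1}X_1\Psi_p\xi$ with $p>0$ and all $t_i>0$. Each letter $X_i$ is $G$, $\bar G$, or some $V_{\alpha_i}^{r_i}(\theta_i)$ with $0<\alpha_i<\frac Q2$ and $\eps\le r_i\le1$. A word has order $\beta=p-\sum\alpha_i$ uniformly. So its leading coefficient is uniformly bounded.

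\begin{lemma}\label{word}
Let $v,v'$ be words of orders $\beta,\beta'$, with leading coefficients $\zeta,\zeta'$. Let $\vartheta\in C_c^\infty(\mathbb R)$. As $L\to\infty$,
\[
I(L):=e^{-(\beta+\beta')L}\la v',\vartheta(c+L)v\ra\longrightarrow\la\zeta',\zeta\ra\int\vartheta(c)e^{-(\beta+\beta')c}dc,
\]
uniformly in $\eps$ and locally uniformly in the parameters $p$.
\end{lemma}

\begin{proof}
At fixed $\eps$ this follows from the definition of $\zeta,\zeta'$, so only uniformity is at issue. By Lemma \ref{small}(ii), replacing each $r_i$ by $r_i\vee r$ changes $I(L)$ by $O(r^\gamma)$, uniformly in $L$. We may thus assume that the scales are bounded below.

Differentiating the equation for $\Psi_p$ gives
\begin{equation}\label{dc}
(\partial_c+p)\Psi_p=-(H+p^2)^{-1}\cT[1]\Psi_p .
\end{equation}
So $T_t(\partial_c+p)\Psi_p$ has order $p-\delta$ uniformly, for $t>0$ and small $\delta\in(0,b]$.

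Now commute $\partial_c$ through the whole product $\la v',\vartheta(c+L)v\ra$. We find that $e^{(\beta+\beta')L}I'(L)$ is a sum of terms of three kinds. In the first, a factor $\Psi_p$ is replaced by $(\partial_c+p)\Psi_p$. In the second, a supercharge is replaced by its commutator with $\partial_c$, for instance $[\partial_c,G]=i[\bar G,M]=O_b(1)$. In the third, $\cT[1]$ is inserted in a factor $T_{t_i}$ and integrated over time. Near the endpoints this integral is controlled by Lemma \ref{small}(iv), which also covers the letter $\vartheta(c+L)$.

In each case the total order drops by at least $\delta$. Write $\vartheta(c+L)$ and its derivatives as bounded multiples of $e^{a(c+L)}$, with $a=\beta+\beta'-\delta/2$. We get $|I'(L)|\le Ce^{-\delta L/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
The vector $T_1V_\alpha^\eps\Psi_{p_1}$ has order $\Re(p_1-\alpha)$ uniformly, by Lemmas \ref{wave}, \ref{gauss} and \ref{small}(ii). Its pairing with $\Psi_{\bar p_3}$ converges uniformly at $c=-\infty$ because $\Re s>0$, and at $c=+\infty$ by Lemma \ref{wall}. This gives holomorphy and the local bounds. Together with the last formula of Lemma \ref{wave}, it also justifies the limit in \eqref{def} and the identity \eqref{op}.

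Let $\alpha$ be real and $y=\max(|\Im p_1|,|\Im p_3|)\ge1$. Put $\beta_i=\Re p_i+\frac12\Re s$, so that $\beta_1+\beta_3=\alpha$. By Lemmas \ref{gauss} and \ref{wall}, for $\tau\le\alpha$,
\begin{align*}
\|\bC_\eps\|&\le|e^{-\tau(p_1^2+p_3^2)}|\;\|e^{\beta_3c}\Psi_{\bar p_3}\|\;\|e^{-\beta_3c}T_\tau V^\eps_\alpha T_\tau e^{-\beta_1c}\|\;\|e^{\beta_1c}\Psi_{p_1}\|\\
&\le C'\exp\big(2\tau y^2+2\alpha^2/\tau+Cy\Re s\big).
\end{align*}
The choice $\tau=\alpha/y$ gives \eqref{growth}.

For the limit at $s=0$, take $v=e^{-p_3^2}T_1V_\alpha^\eps\Psi_{p_1}\xi$, $v'=\Psi_{p_3}\xi'$ and $\int\vartheta=1$ in Lemma \ref{word}. Then $\la\xi',\bC_\eps\xi\ra=\int e^{-sL}I(L)\,dL$. The integral over $L<0$ is uniformly bounded by Lemma \ref{wall}. Also $\la\zeta',\zeta\ra=e^{(p_1-\alpha)^2-p_3^2}\la\xi',\xi\ra$, which tends to $\la\xi',\xi\ra$ as $s\to0$. So $s\,\bC_\eps\to1$, uniformly in $\eps$.
\end{proof}

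\begin{proof}[Proof of Proposition \ref{fusion}]
Write $p=p_0$, $\alpha=\alpha_1$, $V^r=V_\alpha^r(0)$ and $q'=q-b>0$. Then $q^2-q'^2=2\omega_1<1$. Put
\[
\mathcal L_t(v)=\Psi_{p_3}^*V^\eps_{\alpha_2}(0)T_tv,\qquad\bC_\eps(\beta)=\bC_\eps(\beta,\alpha_2,p_3).
\]
For $0<\beta\le q$ and $t\ge1$ we have $\|\mathcal L_t(v)\|\le Ce^{t\beta^2}\|v\|_\beta$ and $\mathcal L_t(\Psi_\beta)=e^{t\beta^2}\bC_\eps(\beta)$. We must show that, as $t\to\infty$ and uniformly in $\eps$,
\begin{equation}\label{goal}
e^{-tq'^2}\mathcal L_t(V^\eps\Psi_p-\Psi_q)\longrightarrow\kappa_\eps\,\bC_\eps(q')\,\sigma .
\end{equation}

\medskip\noindent$\diamond$ \emph{Step 1: if $v$ is a word of order $\beta\in(0,q]$ with leading coefficient $\zeta$, then $e^{-t\beta^2}\mathcal L_t(v)\to\bC_\eps(\beta)\Pi\zeta$ uniformly.}

The vector $w=e^{-u\beta^2}T_uv-\Psi_\beta\Pi\zeta$ is a combination of words. Its leading coefficient has norm at most $Ce^{-u}$. By Lemma \ref{word}, $\|\mathbf 1_{c<-L}w\|_\beta\le Ce^{-u}$ for some $L$ independent of $\eps$. The rest of $w$ has order $\beta/2$ uniformly. So
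\[
e^{-t\beta^2}\|\mathcal L_t(w)\|\le Ce^{-u}+C_ue^{-3t\beta^2/4}.
\]
Let $t\to\infty$, then $u\to\infty$.

\medskip\noindent$\diamond$ \emph{Step 2: the left side of \eqref{goal} converges uniformly.}

Write $V^\eps=e^{\alpha c}-\int_\eps^1\partial_rV^r\,dr$ and use \eqref{scale}. From \eqref{duhamel} and its adjoint,
\begin{align*}
\mathcal L_t(V^ra(h)\Psi_p)&=\int_0^\infty e^{-up^2}\mathcal L_t\big(V^rT_u\cT[k_u]\Psi_p\big)\,du,\\
\mathcal L_t(a(h)^*V^r\Psi_p)&=\int_0^{t-2}\mathcal L_{t-u}\big(\cT[\bar k_u]T_uV^r\Psi_p\big)\,du+O\big(re^{t(q^2-1)}\big)\qquad(t\ge3).
\end{align*}
Divide by $e^{tq'^2}$. For fixed $r$ and $u>0$, the integrands are angular averages of combinations of words of order $q'$. They converge uniformly by Step 1. For $u\le1$ they are dominated by Lemma \ref{small}(iv). For $u\ge1$ they are dominated by $Ce^{2\omega_1u}\|k_u\|_\infty$, and $\|k_u\|_\infty\le Ce^{-u\max(1,1/4r)}$. So both expressions converge uniformly for each fixed $r$.

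Next apply Lemma \ref{small}(i) with $\delta=b$; its exponent is $b(Q-2\alpha-b)=2bq'>0$. It shows that both expressions are $O(r^{2bq'}e^{tq'^2})$. We may therefore integrate against $dr/r$.

For the term $e^{\alpha c}$, note that $(H+q^2)e^{\alpha c}\Psi_p=-2\alpha e^{\alpha c}(\partial_c+p)\Psi_p$. With \eqref{dc} this gives
\[
\frac d{dt}\Big(e^{-tq^2}\mathcal L_t(e^{\alpha c}\Psi_p)\Big)=-2\alpha e^{-tq^2}\int_0^\infty e^{-up^2}\mathcal L_t\big(e^{\alpha c}T_u\cT[1]\Psi_p\big)\,du .
\]
As above, the right side is $e^{-2\omega_1t}$ times a uniformly convergent function. The function differentiated on the left tends to $\bC_\eps(q)$, by Step 1. Integrating from $t$ to $\infty$ completes Step 2.

\medskip\noindent$\diamond$ \emph{Step 3: the value of the limit.}

It remains to compute at fixed $\eps$. For $\beta>b$, the construction in Lemma \ref{wave} gives
\[
\Psi_\beta=\chi e^{-\beta c}-\chi e^{(b-\beta)c}(N+2b\beta-b^2)^{-1}\mathcal Y
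\]
up to order less than $\beta-b$. Let $\hat V=e^{-\alpha c}V^\eps$. Then, up to order less than $q'$,
\[
V^\eps\Psi_p-\Psi_q=\chi e^{-qc}(\hat V-1)+\chi e^{-q'c}\big((N+2\omega_1)^{-1}-\hat V(N+bQ)^{-1}\big)\mathcal Y .
\]
Since $\Pi(\hat V-1)\Pi=0$, the free evolution of the first term is $O(e^{t(q^2-1)})$, which is negligible. By Duhamel's formula, that term also creates at time $u$ the source $-\chi e^{-q'c}\mathcal Ye^{u(q^2-N)}(\hat V-1)$, plus terms of lower order and of size $O(e^{u(q^2-1)})$.

On the ground space we have
\[
\Pi\hat Ve^{-uN}\mathcal Y\Pi=\Pi\mathcal Ye^{-uN}\hat V\Pi=-b\sigma J_\eps(u),\qquad J_\eps(u)=\oint e^{\alpha b\,\E[\varphi^\eps(0,0)\varphi^\eps(u,\theta)]}.
\]
Hence \eqref{goal} holds with
\[
\kappa_\eps=b\Big(\int_0^\infty e^{-bQu}J_\eps(u)\,du+\int_0^\infty e^{2\omega_1u}(J_\eps(u)-1)\,du-\frac1{2\omega_1}\Big).
\]
As $\eps\to0$ this tends, by dominated convergence, to the analytic continuation of $\frac b{2\pi}\int_{\mathbb C}|x|^{bQ-2}|1-x|^{-2b\alpha}d^2x$. By \eqref{beta} the limit is $\kappa$.
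\end{proof}

\section{Special functions}\label{special}

In the notation of Section \ref{shift}, Gauss's connection formulas are
\begin{equation}\label{conn}
\begin{aligned}
F_1&=\frac{\Gamma(\sC)\Gamma(\nu)}{\Gamma(\sC-\sA)\Gamma(\sC-\sB)}\,g_1+\frac{\Gamma(\sC)\Gamma(-\nu)}{\Gamma(\sA)\Gamma(\sB)}\,g_2,\\
F_2&=\frac{\Gamma(2-\sC)\Gamma(\nu)}{\Gamma(1-\sA)\Gamma(1-\sB)}\,g_1+\frac{\Gamma(2-\sC)\Gamma(-\nu)}{\Gamma(1+\sA-\sC)\Gamma(1+\sB-\sC)}\,g_2 .
\end{aligned}
\end{equation}
Under \eqref{range} the numbers $\sA,\sB,\sC,\sC-\sA,\sC-\sB$ lie in $(0,1)$, so none of these coefficients vanishes. We also used the complex beta integral
\begin{equation}\label{beta}
\int_{\mathbb C}|x|^{2u-2}|1-x|^{2v-2}d^2x=\pi\,l(u)\,l(v)\,l(1-u-v)\qquad(u,v>0,\ u+v<1).
\end{equation}

The function $\Upsilon_b$ of \cite{ZZ} is entire. For $|\Re x|<\frac Q2$ it is given by
\[
\ln\Upsilon_b(\tfrac Q2+x)=\int_0^\infty\Big(x^2e^{-t}-\frac{\sinh^2(xt/2)}{\sinh(bt/2)\sinh(t/2b)}\Big)\frac{dt}t .
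\]
It satisfies $\Upsilon_b(x+b)=l(bx)b^{1-2bx}\Upsilon_b(x)$. Hence $\UN$ and $\UR$ are invariant under $x\mapsto Q-x$, have no zero in $0<\Re x<Q$, and satisfy
\begin{equation}\label{Ushift}
\UN(x+b)=l(\tfrac{1+bx}2)\,b^{-bx}\,\UR(x),\qquad\UR(x+b)=l(\tfrac{bx}2)\,b^{1-bx}\,\UN(x).
\end{equation}
In particular $\mathcal C^\eta$ has no zero or pole in the domain of Section \ref{shift}. Since $\UN$ has a simple zero at $0$, we have $s\,\mathcal C^+\to1$ as $s\to0$.

\medskip\noindent$\diamond$ \emph{The shift equation.} With $\alpha=\alpha_2$ and $k=\eta p_3$, the quotient $\Lambda\,\mathcal C^{-\eta}(q-b,p_3)/\mathcal C^\eta(q,p_3)$ equals
\[
\frac{\UR(2q-2b)}{\UR(2q)}\cdot\frac{\UN(\alpha-q-k)}{\UR(\alpha-q-k+b)}\cdot\frac{\UN(\alpha+q+k)}{\UR(\alpha+q+k-b)}\cdot\frac{\UR(\alpha+q-k)}{\UN(\alpha+q-k-b)}\cdot\frac{\UR(\alpha-q+k)}{\UN(\alpha-q+k+b)} .
\]
By \eqref{Ushift} the five factors are
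\[
\frac{l(\sC)}{l(1-b\alpha_1)},\qquad\frac1{l(\sA)},\qquad\frac1{l(\sB)},\qquad\frac1{l(\sC-\sA)},\qquad\frac1{l(\sC-\sB)},
\]
up to powers of $b$ whose product is $b^{-1-b^2}$. So $\mathcal C^\eta$ satisfies \eqref{shifteq}.

\medskip\noindent$\diamond$ \emph{The constant of Corollary \ref{NS}.} Its quotient by $\mathcal C^+(q,p_3)$ is the product of the last two factors above and of
\[
\frac{\UN(2q-b)}{\UR(2q)}\cdot\frac{\UN(2k+b)}{\UR(2k)},\qquad k=p_3 .
\]
The two new factors give $l(\sC)$ and $l(\nu)$, and the powers of $b$ cancel. This agrees with $Y_1/X_1$ in \eqref{XY}.

\medskip\noindent$\diamond$ \emph{Growth.} For real $|x|<\frac Q2$, the integral formula gives
\[
\ln\Big|\frac{\Upsilon_b(\frac Q2+x+iy)}{\Upsilon_b(\frac Q2+iy)}\Big|=\int_0^\infty\Big(x^2e^{-t}-\frac{\sinh^2(xt/2)\cos(yt)}{\sinh(bt/2)\sinh(t/2b)}\Big)\frac{dt}t=O(\ln|y|)
\]
as $|y|\to\infty$, locally uniformly in $x$. Suppose $\Im p_1=\pm\Im p_3=y$. Then the numerator and the denominator of $\mathcal C^\eta$ each contain exactly two factors with non-real argument, all of imaginary part $\pm2y$. So $\mathcal C^\eta$ and $1/\mathcal C^\eta$ grow at most polynomially in $y$.

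\end{document}
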